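\documentclass[12pt]{article}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}

\title{Avoidable subgraphs and average degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine all graphs $F$ such that large average degree forces an $F$-free subgraph of large
average degree: they are exactly the graphs that contain a $4$-cycle or an odd cycle.
For every other graph $F$, we construct $C_4$-free bipartite graphs of arbitrarily large average degree
in which all subgraphs with no induced copy of $F$ have average degree $O(|V(F)|^3)$.
Hence, neither the theorem of K\"uhn and Osthus on $C_4$-free subgraphs nor its induced version extends
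to any further forbidden graph. In particular, the conjectures of Thomassen and of McCarty on subgraphs of
large girth are false.
\end{abstract}

A graph is \emph{$F$-free} if it has no subgraph isomorphic to $F$. Following Christoph, Janzer, Petrova and
Steiner~\cite{cjps}, we call a graph $F$ \emph{avoidable} if for every $k$ there exists $d$ such that every
graph of average degree at least $d$ has an $F$-free subgraph of average degree at least $k$. A class of graphs
is \emph{hereditary} if it is closed under induced subgraphs, and it has \emph{bounded average degree} if
one constant bounds the average degrees of all its members.

A basic question in the theory of sparse graphs is which subgraphs witness that a graph is not sparse.
Dvo\v{r}\'ak~\cite{dvorak}, building on the work of K\"uhn and Osthus~\cite{koind}, proved that a class
fails to have bounded expansion if and only if, for some $k\ge 0$, its members contain induced
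$k$-subdivisions of graphs of arbitrarily large average degree. For $k=0$, this says nothing about what the
witnesses look like, and it is natural to ask how simple they can be made. Considering a maximum cut shows
that odd cycles can always be removed, and $4$-cycles can be removed as well.

\begin{theorem}[K\"uhn and Osthus~\cite{koc4}]\label{thm-ko}
For every $k$ there exists $d$ such that every graph of average degree at least $d$ has a $C_4$-free
bipartite subgraph of average degree at least $k$.
\end{theorem}

For induced subgraphs, cliques and bicliques are the only additional obstructions.

\begin{theorem}[Kwan, Letzter, Sudakov and Tran~\cite{klst}, McCarty~\cite{mccarty}]\label{thm-ind}
For all $s$ and $k$ there exists $d$ such that every graph of average degree at least $d$ has an induced
subgraph that is $K_s$, or $K_{s,s}$, or a $C_4$-free bipartite graph of average degree at least $k$.
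\end{theorem}

In 1983, Thomassen~\cite{thomassen} conjectured that the subgraph in Theorem~\ref{thm-ko} can be required to
have arbitrarily large girth; equivalently, that every graph with a cycle is avoidable. McCarty~\cite{mccarty}
made the same conjecture for Theorem~\ref{thm-ind}. Thomassen's conjecture holds for graphs whose maximum degree
is not too large compared to their average degree~\cite{dr}, but the literature leaves it open for every girth
greater than six; see~\cite{cjps} and the survey of Du and McCarty~\cite{survey}.

We show that Theorems~\ref{thm-ko} and~\ref{thm-ind} are the complete answer: not a single further graph can be
excluded.

\begin{theorem}\label{thm-main}
For every $C_4$-free bipartite graph $F$, there exists an integer $k=O(|V(F)|^3)$ and $C_4$-free bipartite
graphs $G$ of arbitrarily large average degree with the following property. Every subgraph of $G$ of average
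degree at least $k$ contains a copy of $F$ which is an induced subgraph of $G$.
\end{theorem}

This gives a characterization of avoidable graphs, both for subgraphs and for induced subgraphs.

\begin{theorem}\label{thm-char}
For a graph $F$, the following statements are equivalent.
\begin{itemize}
\item[(a)] $F$ contains a $4$-cycle or an odd cycle.
\item[(b)] $F$ is avoidable.
\item[(c)] For every $s$ and every hereditary class $\GG$ containing neither $K_s$ nor $K_{s,s}$, if the
$F$-free members of $\GG$ have bounded average degree, then so does $\GG$.
\item[(d)] The same as (c), with the members of $\GG$ that have no induced copy of $F$ in place of the
$F$-free ones.
\end{itemize}
\end{theorem}

The case $F=C_6$ already refutes the conjectures of Thomassen and McCarty. However, Theorem~\ref{thm-main}
also rules out all their weakenings in which large girth is replaced by local sparsity. Indeed, taking $F$ to
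be the incidence graph of a large projective plane, we obtain the following.

\begin{corollary}
For every $c$ there exist $g$ and $k$, and graphs of arbitrarily large average degree in which every subgraph
of average degree at least $k$ has a subgraph with at most $g$ vertices and minimum degree at least $c$.
\end{corollary}

A similar phenomenon for induced subgraphs of graphs of large chromatic number was found by Gir\~ao et
al.~\cite{girao}. The analogue of Thomassen's conjecture for the chromatic number, a problem of Erd\H{o}s and
Hajnal, was recently answered in the negative; see~\cite{nw}.

Let us outline the proof. As in the construction of Pyber, R\"odl and Szemer\'edi~\cite{prs} (see
also~\cite{dkmr}), the graph $G$ is the incidence graph of $d$ partitions of a set, with parts of very different
sizes. For each $r$-tuple of the partitions, where $r$ is the size of one side of $F$, we plant gadgets at a
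separate scale, so that any set that is dense in a gadget contains $F$. The difficulty is that the edges of the
gadgets could themselves be combined to a dense $F$-free subgraph. To prevent this, each move in a gadget also
shifts the coordinates of all the larger scales. We show that the shifts force any subgraph of large average
degree to be dense in a gadget of a larger scale. This last step combines a spectral bound with the expansion of a
random structure, an idea familiar from the lossless expanders of Capalbo, Reingold, Vadhan and
Wigderson~\cite{crvw}.

\section{The construction}

Let $[n]=\{1,\ldots,n\}$ and let $e_1,\ldots,e_n$ be the unit vectors. A \emph{corner} is a set
$\{u+he_1,\ldots,u+he_n\}$ with $h\ne0$. The only external result needed for Theorem~\ref{thm-main} is the
following case of the multidimensional Szemer\'edi theorem for random sets.

\begin{theorem}[Schacht~\cite{schacht}, Conlon and Gowers~\cite{cg}]\label{thm-corner}
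For all $n\ge3$ and $\eps>0$ there exists $c$ as follows. Let $Y$ contain each element of $[P]^n$
independently with probability $p\ge cP^{-1/(n-1)}$. With probability tending to $1$ as $P\to\infty$, every
subset of $Y$ of size at least $\eps|Y|$ contains a corner.
\end{theorem}

We also need two expansion lemmas. Throughout, $X=\ZZ_N$ for a large integer $N$. For a finite set $U$, a
\emph{random tiling} of $U\times X$ is obtained by choosing independent uniformly random permutations
$\sigma_u$ of $X$ for $u\in U$; its \emph{tiles} are the sets $\{(u,\sigma_u(\xi)):u\in U\}$ for $\xi\in X$.

\begin{lemma}\label{lemma-tile}
For every $K$ there exists $\delta(K)>0$ as follows. Let $|U_1|,|U_2|\le K$, and tile all rows and columns of
the product $(U_1\times X)\times(U_2\times X)$ by independent random tilings. With probability tending to $1$
as $N\to\infty$, every non-empty set $E$ such that each tile intersecting $E$ contains at least four points of
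$E$ has at least $\delta(K)N$ points in some row.
\end{lemma}
\begin{proof}
Consider $k\le N/2$ points in one row, and expose their tiles one by one. Each point falls into a previously
seen tile with probability at most $2k/N$. If every tile used contains at least four of the points, then this
happens at least $3k/4$ times, which has probability at most $2^k(2k/N)^{3k/4}\le(6k/N)^{3k/4}$. The bound is
trivially true for $k>N/2$, and it also applies to columns.

The number of sets of size $m$ with prescribed numbers $k_1,k_2,\ldots$ of points in the rows and
$l_1,l_2,\ldots$ in the columns is at most $m!/(\prod k_i!\prod l_i!)$. As $k!\ge(k/3)^k$, the expected number
of sets $E$ of size $m$ as in the statement is at most
$$(9m)^m(6/N)^{3m/2}\,\Sigma^2,\qquad\text{where}\quad\Sigma=\sum\prod_i k_i^{-k_i/4}$$
and the sum is over the sequences of $KN$ numbers from $\{0,4,5,\ldots\}$ with sum $m$.
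There is an absolute constant $c_0$ such that $1+\sum_{k\ge4}(x/k)^{k/4}\le\exp(c_0x)$ for all $x>0$: for
$x\le1$ the sum is $O(x)$, while for $x\ge1$ each term is at most $\exp(x)$ and the terms with $k\ge16x$ are at
most $2^{-k}$. Taking $x=m/N$ gives $\Sigma\le(N/m)^{m/4}\exp(c_0Km)$. Hence, the expectation is at most
$(c_1\sqrt m/N)^m$, where $c_1$ depends only on $K$. The sum of these bounds over $1\le m\le(N/2c_1)^2$ tends
to $0$. A larger set has at least $N/(4c_1^2K)$ points in some row.
\end{proof}

\begin{lemma}\label{lemma-mix}
Let $\gamma,c>0$, let $N$ be sufficiently large, and let $Z$ be an abelian group of order at most $N^c$. There
exists a function $f:X^2\to Z$ as follows. If $E\subseteq X^2\times Z$ is non-empty and its images under the maps
$$(x_1,x_2,z)\mapsto(x_2,z-f(x_1,x_2))\quad\text{and}\quad(x_1,x_2,z)\mapsto(x_1,z)$$
both have size at most $|E|/(\gamma N)$, then $|E|\ge\gamma^2N^2|Z|/2$.
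\end{lemma}
\begin{proof}
Choose $f$ uniformly at random. For a non-trivial character $\psi$ of $Z$, consider the $N\times N$ matrix with
entries $\psi(f(x_1,x_2))$. The inner product of two distinct rows is a sum of $N$ independent variables of
modulus $1$ and mean $0$. By Hoeffding's inequality and the union bound, we can fix $f$ so that all these inner
products, for all non-trivial $\psi$, have modulus at most $N^{0.6}$. Each of the matrices then has operator norm
at most $2N^{0.8}$.

Let $I$ and $J$ be the two images. Clearly, $|E|$ is at most the number of triples $(x_1,x_2,z)$ mapped to $I$
by the first map and to $J$ by the second one. Expand this number in the characters of $Z$. The trivial character
contributes $|I||J|/|Z|$, and by the Cauchy--Schwarz inequality and Parseval's identity, the others contribute
at most $2N^{0.8}\sqrt{|I||J|}$. Thus,
$|E|\le|E|^2/(\gamma^2N^2|Z|)+2N^{-0.2}|E|/\gamma$, and the last term is at most $|E|/2$.
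\end{proof}

\paragraph{Parameters.}
Fix a $C_4$-free bipartite graph $F$ with parts $[n]$ and $B_F$, and let $r=|B_F|$. By adding $O(|V(F)|)$
vertices, we can assume that $n\ge3$, $r\ge1$, and all vertices of $B_F$ have degree at least two. Let
$C=4(n^2r+1)$ and let $d>4r$ be an arbitrary integer. The elements of $[d]$ are called \emph{types}. List all
$r$-element subsets of $[d]$ as $\tau_1,\ldots,\tau_M$, so that
$\max\tau_1\ge\max\tau_2\ge\ldots\ge\max\tau_M$. For each $i$, fix a bijection between $\tau_i$ and $B_F$. Let
$F_i(t)\subseteq[n]$ be the neighborhood of the vertex corresponding to $t\in\tau_i$, and let
$F_i(t)=\emptyset$ for $t\notin\tau_i$. Let $\eta=1/(4d^5M^5)$.

The construction has $M$ \emph{stages}, and stage $i$ consists of \emph{levels} $(i,c)$ for $c\in[q_i]$. We
order the levels lexicographically and number them $j=1,2,\ldots$. Each level $j=(i,c)$ has an integer parameter
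$R_j$, and we set
$$P_j=R_j^{nr},\qquad U_j=\ZZ_{P_j}^n,\qquad\Delta_j=\Delta_{j-1}|U_j|,$$
where $\Delta_0=1$. Let $W_j^t$ be the subgroup of $U_j$ consisting of the vectors supported on $F_i(t)$ whose
entries sum to zero. Since $F$ is $C_4$-free,
\begin{equation}\label{eq-W}
W_j^s\cap W_j^t=\{0\}\quad\text{for distinct types $s$ and $t$.}
\end{equation}
If $j$ is the last level before stage $i$ (or $j=0$ for $i=1$), then we let
$$D_i=d\Delta_j,\quad q_i=D_i^{20},\quad L_i=D_i^{14},\quad\Gamma_i=dD_i^{9L_i+2},\quad
\kappa_i=16(r^2+1)\Gamma_i/\eta.$$
Once the parameters of stage $i$ are chosen, we let $K_i=\max_c|U_{i,c}|$, let $\delta_i=\delta(K_i)$ be given
by Lemma~\ref{lemma-tile}, and set
$$\gamma_i=\frac{\eta\delta_i}{2\Gamma_iK_i^2},\qquad\beta_i=\frac{\gamma_i^2}{2K_i^2},\qquad
\eps_{i+1}=\min(\eps_i,\beta_i),$$
where $\eps_1=1$. The integers $R_j$ are chosen one by one, each sufficiently large in terms of $F$, $d$ and the
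previous ones. In particular, for $j=(i,c)$ we require that
\begin{equation}\label{eq-R}
R_j^{1/2}\ge q_i\kappa_i\Delta_{j-1}.
\end{equation}
None of these numbers depends on $N$, which is chosen last and sufficiently large.

Let $\Lambda_i=\prod_{c\in[q_i]}(U_{i,c}\times X)$. We write its elements as $\lambda=(\lambda_c)_c$ with
$\lambda_c=(u_c,x_c)$, and we call $u_c$ the \emph{$c$-th label}. Let
$$Y_i=\Lambda_1\times\ldots\times\Lambda_i,\qquad Z_i=\Lambda_{i+1}\times\ldots\times\Lambda_M,\qquad
A=Y_M=Y_i\times Z_i.$$
The elements of $A$ are called \emph{points}. When discussing stage $i$, the \emph{fibre} of $y\in Y_{i-1}$ is
the set $\{y\}\times Z_{i-1}=\{y\}\times\Lambda_i\times Z_i$. Let $f_i$ be the function given by
Lemma~\ref{lemma-mix} for $\gamma_i$ and $Z_i$.

\paragraph{Flats.}
For each level $j$ and type $t$, we define a partition of $A$ into \emph{$t$-flats of level $j$}. These
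partitions get coarser as $j$ grows, the flats of level $0$ are single points, and those of level $j$ have size
at most $\Delta_j$. The flats \emph{of stage $i$} are those of its last level. They satisfy the following.
\begin{itemize}
\item[(F1)] The partition into $t$-flats of stage $i$ is invariant under translations by $Z_i$, and each of
these flats projects injectively to $Y_i$. Hence, their projections partition $Y_i$; we call them the
\emph{$t$-flats of $Y_i$}.
\item[(F2)] Two flats of $Y_i$ of different types have at most one common element.
\end{itemize}

Suppose that the flats of stage $i-1$ have been defined. Let $y$ and $y'$ belong to the same $t$-flat of
$Y_{i-1}$. By (F1), the $t$-flats of stage $i-1$ define a bijection from the fibre of $y$ to the fibre of $y'$,
and this bijection is the translation by a vector $v_t(y,y')\in Z_{i-1}$. We call it the \emph{transport}.

The \emph{distance} in $Y_{i-1}$ is measured in the graph in which two elements are adjacent if they lie in a
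common flat. A ball of radius $\rho$ has at most $D_i^\rho$ elements, and so there is a coloring
$\chi:Y_{i-1}\to[q_i]$ that gives different colors to distinct elements at distance at most $20$. Two elements
of $Y_{i-1}$ \emph{touch} if they lie in a common flat whose type belongs to $\tau_i$; in particular, each
element touches itself.

Let $y\in Y_{i-1}$ have color $c$. We define an action of $U_{i,c}$ on the fibre of $y$, the \emph{action of
$y$}. For $\lambda\in\Lambda_i$, let
$$\varphi_y(\lambda)=\sum_{c'}f_i(x_c,x_{c'}),$$
where the sum is over the colors $c'>c$ that do not appear at distance at most $6$ from $y$. Let
$\rho_y(\lambda)$ be the tuple of the entries $\lambda_{c'}$ such that no element of color $c'$ touches $y$. For
each $y$ and each value of $\rho_y$, choose an independent random tiling of $U_{i,c}\times X$, given by
permutations $\sigma_u$. An element $w\in U_{i,c}$ acts on the point $(y,\lambda,z)$ by replacing
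$\lambda_c=(u,x)$ with
$$\bigl(u+w,\ \sigma_{u+w}(\sigma_u^{-1}(x))\bigr),$$
using the tiling for $y$ and $\rho_y(\lambda)$. It keeps the other entries of $\lambda$, and it changes $z$ so
that $z-\varphi_y(\lambda)$ is preserved. This action commutes with translations by $Z_i$. Its orbits are called
\emph{cells}; they partition $A$, and the $c$-th label identifies each cell in the fibre of $y$ with $U_{i,c}$.

For $t\notin\tau_i$, the $t$-flats do not change during stage $i$. Let $t\in\tau_i$ and let $b$ be a $t$-flat of
$Y_{i-1}$. The $t$-flats of stage $i-1$ that project to $b$ correspond to the points of the fibre of any $y\in b$,
and thus the action of $y$ is also an action on these flats. The actions of distinct $y,y'\in b$ commute. Indeed,
the action of $y$ changes only $\lambda_{\chi(y)}$ and $z$, the changes do not depend on $z$ or on
$\lambda_{\chi(y')}$, and the same holds with $y$ and $y'$ exchanged; these properties are not affected by the
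transport. Hence, for each $c\in[q_i]$, the group
$$\prod_{y\in b,\ \chi(y)\le c}W^t_{i,\chi(y)}$$
acts on these flats. The \emph{$t$-flats of level $(i,c)$} are the unions of its orbits. Such a flat is
\emph{active} if $b$ contains an element of color $c$. An active flat of level $j$ is a union of $|W^t_j|$ flats
of level $j-1$, and any other flat of level $j$ is already a flat of level $j-1$.

Each $t$-flat of $Y_i$ projects onto a $t$-flat of $Y_{i-1}$. Moreover, the definition gives the following, also
for $t\notin\tau_i$.
\begin{itemize}
\item[(F3)] Let $p$ and $p'$ lie in a $t$-flat of stage $i$ that projects to $b\subseteq Y_{i-1}$, and let
$y,y'\in b$ be their projections. The $c$-th label of the $Z_{i-1}$-coordinate of $p'$, minus that of $p$, minus
that of $v_t(y,y')$, belongs to $W^t_{i,c}$ if $c\in\chi(b)$ and is zero otherwise. If $y=y'$ and all these
differences are zero, then $p=p'$.
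\end{itemize}
This implies (F1) for stage $i$. To see (F2), consider two elements of $Y_i$ in a common $s$-flat and a common
$t$-flat, where $s\ne t$. By (F2) for stage $i-1$, they project to the same $y\in Y_{i-1}$, and $\chi(y)$ is the
only color that appears both in the $s$-flat and in the $t$-flat of $y$. By (F3) and (\ref{eq-W}), the two
elements have the same labels, and so they are equal.

\paragraph{Lines and sheets.}
Let $t\in\tau_i$, let $y$ and $y_*$ belong to the same $t$-flat of $Y_{i-1}$, and let $c=\chi(y_*)$. Transport
the action of $y_*$ to the fibre of $y$. The orbits of $W^t_{i,c}$ are the \emph{$t$-lines of stage $i$ with
anchor $y_*$}. Each active $t$-flat of level $j=(i,c)$ is a union of at most $\Delta_{j-1}$ such lines. A
\emph{long line} with anchor $y_*$ is the image under the same transport of a subset of the fibre of $y_*$
obtained by fixing $z-\varphi_{y_*}(\lambda)$ and all $\lambda_{c'}$ with $c'\ne c$. Each line is contained in a
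unique long line with the same anchor.

A \emph{pattern} of stage $i$ is a tuple $(t,y,y',v,y_*,y'_*)$ such that $t\in\tau_i$, the elements $y_*$ and
$y'_*$ lie in the $t$-flats of $y$ and $y'$ in $Y_{i-1}$, respectively, and the point $(y',v)$ can be reached
from $(y,0)$ in at most $9L_i$ steps, each within a flat of stage $i-1$. By (F1), there are at most $\Gamma_i$
patterns with a given $y$, and at most $\Gamma_i$ with a given $y'$. The pattern is \emph{near} if $y_*$ and
$y'_*$ do not touch and their distance is at most $6$, and it is \emph{far} if their distance is between $7$ and
$11$.

A near or far pattern gives two actions on $Z_{i-1}=\Lambda_i\times Z_i$. The first one is the action of $y_*$
transported to the points $(y,\zeta)$, and the second one is the action of $y'_*$ transported to the points
$(y',\zeta+v)$, where $\zeta\in Z_{i-1}$. Let $c_1=\chi(y_*)$ and $c_2=\chi(y'_*)$; note that $c_1\ne c_2$. For
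$k\in\{1,2\}$, the $k$-th action changes only $\lambda_{c_k}$ and $z$, and it preserves $z-\varphi_k(\lambda)$,
where $\varphi_1$ and $\varphi_2$ are obtained from $\varphi_{y_*}$ and $\varphi_{y'_*}$ by translating the
argument.

If the pattern is near, then $\varphi_1$ does not depend on $\lambda_{c_2}$ and $\varphi_2$ does not depend on
$\lambda_{c_1}$. Both actions then preserve the \emph{sheets} of the pattern, which are the sets obtained by
fixing $z-\varphi_1(\lambda)-\varphi_2(\lambda)$ and all $\lambda_c$ with $c\notin\{c_1,c_2\}$. The coordinates
$(\lambda_{c_1},\lambda_{c_2})$ identify a sheet with $(U_{i,c_1}\times X)\times(U_{i,c_2}\times X)$, and its
rows are long lines with anchor $y_*$. Since $y_*$ and $y'_*$ do not touch, $\rho_{y_*}$ includes
$\lambda_{c_2}$ and $\rho_{y'_*}$ includes $\lambda_{c_1}$. Hence, conditioned on the previous stages, the orbits
of the two actions form independent random tilings of the rows and columns of the sheet. A sheet $\Sigma$ is
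\emph{bad} if the conclusion of Lemma~\ref{lemma-tile} fails for it, and in that case we also call the points of
$\{y\}\times\Sigma$ \emph{bad}.

\paragraph{Pieces.}
Next, we partition the flats into \emph{pieces} at random. The $t$-pieces of level $0$ are single points. At level
$j$, each $t$-piece of level $j-1$ contained in an active $t$-flat of level $j$ receives an independent uniformly
random \emph{tag} from $[R_j]$. The pieces that lie in the same active flat and have the same tag are merged. This
gives the $t$-pieces of level $j$. The \emph{final} pieces are those of the last level.

Consider a cell in the fibre of an element of color $c$, and let $j=(i,c)$. For each $t\in\tau_i$, the points of
the cell lie in distinct $t$-flats of level $j-1$, because their $c$-th labels differ. Thus, they receive
independent vectors of tags from $[R_j]^{\tau_i}$. A \emph{class} of the cell consists of all its points with a
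given vector of tags. The points of a class are \emph{bad} if it has a subset of size at least
$\eps_iR_j^{-r}|U_j|$ that contains no corner of $U_j$.

A \emph{link} of level $j$ and type $t$ is a pair of points that lie in the same $t$-piece of level $j$, but in
different $t$-pieces of level $j-1$. A set of links of level $j$ is \emph{acyclic} if for each $t$, its links of
type $t$ form a forest (without parallel edges) on the $t$-pieces of level $j-1$. A set $Q\subseteq A$ is a
\emph{tangle} of level $j$ if there exist
\begin{itemize}
\item a tree with vertex set $Q$, with $\theta$ edges contained in flats of level $j$ and all the other edges
contained in flats of level $j-1$, and
\item an acyclic set of $\mu\ge C\theta+2^{-j}|Q|$ links of level $j$ in $Q$, such that for each of them, the
flat of its level and type containing it has at most $R_j^{1/2}$ points in $Q$.
\end{itemize}
The points of tangles are also \emph{bad}. Let $A'$ be the set of points that are not bad for any of the three
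reasons.

\begin{lemma}\label{lemma-bad}
With positive probability, $|A'|\ge|A|/2$.
\end{lemma}
\begin{proof}
It suffices to show that for each of the three reasons, the expected number of bad points is at most $|A|/10$.
Each point is in at most $\Gamma_i$ sets $\{y\}\times\Sigma$ of stage $i$. By Lemma~\ref{lemma-tile}, the claim
for sheets holds when $N$ is large.

A class of a cell of level $j$ is a random subset of $U_j$, containing each element with probability
$p=R_j^{-r}=P_j^{-1/n}$. Identify $U_j$ with $[P_j]^n$. By Theorem~\ref{thm-corner} applied with $\eps_i/2$, and
since the size of the class is at most $2p|U_j|$ with high probability, the class is bad with a probability $\pi$
that tends to $0$ as $R_j\to\infty$. By the Cauchy--Schwarz inequality, the expected number of its bad points is
at most $\sqrt{2\pi}\,p|U_j|$. As $\eps_i$ depends only on the previous stages, we can choose $R_j$ so that
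$\sqrt{2\pi}\le1/(10M)$. Each point lies in one cell of each stage, and the claim for classes follows.

For tangles of level $j$, condition on all flats and on the pieces of level $j-1$, and write $R=R_j$. Fix $\mu$,
$\theta$ and $\nu=|Q|$; we have $\nu\le2^j\mu$ and $\theta\le\mu/C$. By (\ref{eq-R}), $\Delta_j\le R^{C/4}$.
Hence, the tree can be chosen in at most $|A|(8d\Delta_{j-1})^\nu R^{C\theta/4}$ ways. The links are chosen from
among at most $r\nu R^{1/2}$ pairs with a type, which can be done in at most $(3r2^jR^{1/2})^\mu$ ways. By
acyclicity, the probability that the tags agree on all the chosen pairs is $R^{-\mu}$. Thus, the expected number
of points in tangles of level $j$ is at most
$$|A|\sum_{\mu\ge1}(2^j\mu)^3\Bigl(3r2^j(8d\Delta_{j-1})^{2^j}R^{-1/4}\Bigr)^\mu.$$
This is at most $2^{-j}|A|/10$ when $R$ is sufficiently large.
\end{proof}

Fix an outcome with $|A'|\ge|A|/2$. Let $G$ be the bipartite graph with parts $A'$ and $B$, where $B$ is the
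disjoint union of the sets of final $t$-pieces for $t\in[d]$, and where each point is adjacent to the $d$ pieces
that contain it. The \emph{type} of an edge is the type of its end in $B$.

\section{The proofs}

Consider a set $S\subseteq A'$. An active flat of level $j$ is \emph{heavy} if it contains more than $R_j^{1/2}$
points of $S$. A point of $S$ is \emph{$(i,t)$-rich} if it lies in a heavy $t$-flat of some level of stage $i$,
and \emph{$t$-rich} if it is $(i,t)$-rich for some $i$. We first show that the incidences with points that are
not rich contribute only a bounded amount to the average degree.

\begin{lemma}\label{lemma-light}
Let $S\subseteq A'$ be non-empty. For each type $t$, let $S_t$ be the set of points of $S$ that are not $t$-rich,
and let $p_t$ be the number of final $t$-pieces intersecting $S_t$. Then $\sum_t(|S_t|-p_t)\le(C+1)|S|$.
\end{lemma}
\begin{proof}
For each type $t$ and each $t$-piece of level $j$, consider the $t$-pieces of level $j-1$ that it contains and
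that intersect $S_t$, and join them into a tree by links with both points in $S_t$. In total, we use $|S_t|-p_t$
links of type $t$. The links of each level form an acyclic set, and none of them lies in a heavy flat of its
level and type. Let $\mu_j$ be the number of these links of level $j$.

View the links as the edges of a multigraph on $S$. Choose a maximal forest greedily, going through the levels in
increasing order, and let $\theta_j$ be the number of its edges of level $j$. Then $\sum_j\theta_j\le|S|$. If
$\sum_j\mu_j>(C+1)|S|$, then $\mu_j>C\theta_j+2^{-j}|S|$ for some $j$. The corresponding inequality also holds
in some component of the multigraph formed by the links of level at most $j$. The vertex set of this component is
a tangle, which contradicts $S\subseteq A'$.
\end{proof}

The next lemma is needed to find anchors that do not touch.

\begin{lemma}\label{lemma-comb}
Let $s$, $t$ and $t'$ be distinct types and let $b_0$ be an $s$-flat of $Y_i$. Let $a$ and $a'$ be distinct
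points of a $t'$-line of stage $i$ in the fibre of $y\in Y_{i-1}$. If the $t$-flats of $Y_i$ containing the
projections of $a$ and $a'$ both intersect $b_0$, then $y$ belongs to the projection of $b_0$ to $Y_{i-1}$.
\end{lemma}
\begin{proof}
Let $\bar b_0$ be the projection of $b_0$, let $b$ be the $t$-flat of $y$, and let $p,p'\in b_0$ lie in the
$t$-flats of $a$ and $a'$, respectively. By (F2), both $p$ and $p'$ project to the unique element $y_0$ of
$b\cap\bar b_0$. Let $y_*$ be the anchor of the line and let $c=\chi(y_*)$. The $c$-th labels of $a'$ and $a$
differ by a non-zero element $w\in W^{t'}_{i,c}$.

Apply (F3) to the three steps of the walk $a,p,p',a'$. The terms $v_t(y,y_0)$ and $v_t(y_0,y)$ cancel, and we
obtain $w=w_t+w_s$. Here $w_t\in W^t_{i,c}$ is zero unless $c\in\chi(b)$, and $w_s\in W^s_{i,c}$ is zero unless
$c\in\chi(\bar b_0)$. By (\ref{eq-W}), neither $w_t$ nor $w_s$ is zero. The elements of
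$b\cup\bar b_0\cup\{y_*\}$ are at distance at most two from $y$ and so have distinct colors; hence,
$y_*\in b\cap\bar b_0$. Now $y_*$ and $y$ lie in a common $t$-flat and in a common $t'$-flat, and (F2) gives
$y=y_*\in\bar b_0$.
\end{proof}

We now come to the main step: if many points are rich at four suitable stages, then they are dense in the
coordinates of all later stages.

\begin{lemma}\label{lemma-main}
Let $i_1>i_2>i_3>i_4$ be stages and let $t_k\in\tau_{i_k}$ for $k\in[4]$, where $t_3,t_4\notin\tau_{i_2}$. Let
$S\subseteq A'$ be non-empty, and let $T\subseteq S$ be a set of at least $4\eta|S|$ points that are
$(i_k,t_k)$-rich for all $k\in[4]$. Then there exists $y\in Y_{i_1}$ such that $T$ contains at least
$\beta_{i_1}|Z_{i_1}|$ points of $\{y\}\times Z_{i_1}$.
\end{lemma}
\begin{proof}
There are at most $|S|/R_j^{1/2}$ heavy $t$-flats of level $j$, and each is a union of at most $\Delta_{j-1}$
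lines. Hence, by (\ref{eq-R}), for each $k\in[4]$ there is a family $\LL_k$ of at most $|S|/\kappa_{i_k}$
$t_k$-lines of stage $i_k$ that covers $T$. Assign to each $a\in T$ a line $\ell_k(a)\in\LL_k$ containing it, and
call the anchor of this line the \emph{$k$-anchor} of $a$.

Let $k\in\{1,2\}$. Two points $(y,\zeta)$ and $(y',\zeta+v)$ of $T$, where $y,y'\in Y_{i_k-1}$, with $k$-anchors
$y_*$ and $y'_*$, form a \emph{near} or \emph{far $k$-pair} if $(t_k,y,y',v,y_*,y'_*)$ is a near or far pattern
of stage $i_k$, respectively. The second point is then a \emph{partner} of the first one.

\medskip\noindent\textbf{Claim 1.} \emph{Let $T'\subseteq T$ and $k\in\{1,2\}$. Assign to each $a\in T'$ the line
$\ell_k(a)$, or assign to each $a\in T'$ the long line containing $\ell_k(a)$, and let $\KK$ be the family of the
assigned sets. Suppose that for at least $\alpha|S|$ points of $T'$, we have chosen a $k$-pair in $T'$ starting
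with this point, where $\alpha>0$. Let $m=\alpha|S|/(2\Gamma_{i_k}|\KK|)$. Then there is a pattern
$(t_k,y,y',v,y_*,y'_*)$ and a non-empty set $E\subseteq Z_{i_k-1}$ such that for each $\zeta\in E$, the points
$(y,\zeta)$ and $(y',\zeta+v)$ form a chosen pair with this pattern. Moreover, each set assigned to a point of
$\{y\}\times E$ is assigned to at least $m$ of its points, and the same holds for $\{y'\}\times(E+v)$.}

\smallskip
Each chosen pair uses two triples, consisting of its pattern, a position (first or second), and the set assigned
to the point in this position. At most $2\Gamma_{i_k}|\KK|$ triples are used. As long as some triple is used by
at least one but fewer than $m$ pairs, discard these pairs. Fewer than $\alpha|S|$ pairs are discarded in total.
The remaining pairs with any one pattern give the set $E$, which proves Claim~1.

If the assigned sets are lines and $\alpha\ge\eta/2$, then $m\ge4$ by the choice of $\kappa_{i_k}$. Suppose that
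moreover the pattern is near. Join two elements of $E$ if their first points or their second points are assigned
the same line, and let $E_0$ be a component of the resulting graph. Each line is contained in a tile, and so
$E_0$ lies in one sheet and each tile intersecting $E_0$ contains at least four of its elements. This sheet is
not bad, since $\{y\}\times E_0\subseteq A'$. Therefore,
\begin{equation}\label{eq-row}
\text{some row of the sheet contains at least $\delta_{i_k}N$ elements of $E_0$.}
\end{equation}

\medskip\noindent\textbf{Claim 2.} \emph{Every set $T'\subseteq T$ of size at least $\eta|S|/2$ contains a near
$2$-pair whose points are joined by a walk of at most three steps within flats of stage $i_2-1$.}

\smallskip
As long as some line of $\LL_3$ or $\LL_4$ is assigned to at least one but at most $r^2$ points of $T'$, remove
these points from $T'$. By the choice of $\kappa_{i_3}$ and $\kappa_{i_4}$, the set $T'$ remains non-empty. Choose
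distinct $a_1,a_2\in T'$ with $\ell_4(a_1)=\ell_4(a_2)$, and let $Q$ be the set of points of $T'$ that are
assigned the line $\ell_3(a_1)$ or $\ell_3(a_2)$. Any two points of $Q$ are joined by a walk of at most three
steps, and so their $2$-anchors are at distance at most $5$ in $Y_{i_2-1}$. We are done unless all these anchors
pairwise touch, and so suppose that they do.

By (F2), distinct points of $\ell_3(a_1)$ project to distinct $t_2$-flats of $Y_{i_2-1}$. Hence, there are at
least $r^2+1$ different anchors, lying in different $t_2$-flats. One of them touches $r^2$ others, and thus some
flat $b_0$ of a type $s\in\tau_{i_2}\setminus\{t_2\}$ contains $r+1$ of the anchors. An anchor outside of $b_0$
would touch two of these $r+1$ anchors through the same flat, contrary to (F2). So, all the anchors lie in $b_0$.

Consequently, for each point of $Q$, the $t_2$-flat of its projection to $Y_{i_2-1}$ intersects $b_0$. The same
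is true after projecting to $Y_{i_3}$. Apply Lemma~\ref{lemma-comb} at stage $i_3$, with the types $s$, $t_2$ and
$t_3$, to each of the lines $\ell_3(a_1)$ and $\ell_3(a_2)$. It follows that the projections of $a_1$ and $a_2$
to $Y_{i_3-1}$ lie in a common $s$-flat. But these projections are distinct and lie in a common $t_4$-flat, and
$t_4\ne s$. This contradicts (F2) and proves Claim~2.

\medskip\noindent\textbf{Claim 3.} \emph{Every set $T'\subseteq T$ of size at least $\eta|S|$ contains both a
near $1$-pair and a far $1$-pair.}

\smallskip
By Claim~2, fewer than $\eta|S|/2$ points of $T'$ have no partner in $T'$ of the kind described there. Apply
Claim~1 with $k=2$ to these partners and to lines. We obtain a near pattern and a connected set $E_0$ in one of
its sheets, and $|E_0|\ge L_{i_1}$ by (\ref{eq-row}), as $N$ is large. The points of $\{y\}\times E_0$ have
distinct projections to $Y_{i_2}$, and thus also to $Y_{i_1-1}$. Since $L_{i_1}>D_{i_1}^{13}$, a connected subset
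of $E_0$ of size $L_{i_1}$ gives two points whose projections to $Y_{i_1-1}$ are at distance at least $14$.

Follow a path between them in this subset. If an edge $\zeta\zeta'$ of the path comes from the second points,
replace it by the sequence $(y,\zeta)$, $(y',\zeta+v)$, $(y',\zeta'+v)$, $(y,\zeta')$. This gives a sequence of
at most $3L_{i_1}$ points of $T'$, in which consecutive points are joined by at most three steps within flats of
stage $i_1-1$. The $1$-anchors of consecutive points are at distance at most $5$, while those of the first and
the last point are at distance at least $12$. Hence, the sequence contains a point whose $1$-anchor is at distance
between $2$ and $6$ from the first $1$-anchor, and also a point for which this distance is between $7$ and $11$.
This proves Claim~3.

\medskip
From now on, let $i=i_1$, and assign to each $a\in T$ the long line containing $\ell_1(a)$. Call $a$ \emph{thick}
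if its long line is assigned to at least $\delta_iN$ points of $T$. Suppose that at least $2\eta|S|$ points of
$T$ are not thick. By Claim~3, at least $\eta|S|$ of them have a near partner that is not thick. Apply Claim~1
with $k=1$ to these pairs and to lines. The row given by (\ref{eq-row}) is a long line assigned to at least
$\delta_iN$ points that are not thick, which is a contradiction.

Hence, there are at least $2\eta|S|$ thick points, and by Claim~3, at least $\eta|S|$ of them have a thick far
partner. At most $|S|/(\delta_iN)$ long lines are assigned to thick points. Applying Claim~1 to long lines, we
obtain a far pattern and a set $E\subseteq\Lambda_i\times Z_i$ such that each long line of either of the two
actions that intersects $E$ contains at least $\eta\delta_iN/(2\Gamma_i)=\gamma_iK_i^2N$ of its elements. Let
$c_1$ and $c_2$ be the colors of the two anchors. We can assume that $\lambda_c$ is constant on $E$ for each
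$c\notin\{c_1,c_2\}$. The rest of the argument is symmetric in the two actions, and so we can also assume that
$c_1<c_2$.

The color $c_2$ does not appear at distance at most $6$ from the first anchor, since such an element would be
distinct from the second anchor and at distance at most $17$ from it. Write $x_1$ and $x_2$ for the
$X$-coordinates of $\lambda_{c_1}$ and $\lambda_{c_2}$. After translating these coordinates, we have
$$\varphi_1=f_i(x_1,x_2)+g_1(x_1)\quad\text{and}\quad\varphi_2=g_2(x_2)$$
for some functions $g_1$ and $g_2$. Let $z'=z-g_1(x_1)-g_2(x_2)$, and let $\bar E$ be the set of the triples
$(x_1,x_2,z')$ arising from the elements of $E$. Then $|E|\le K_i^2|\bar E|$. The pair $(x_2,z'-f_i(x_1,x_2))$ is
constant on the long lines of the first action, and the pair $(x_1,z')$ on those of the second one. So, each of
these pairs takes at most $|E|/(\gamma_iK_i^2N)\le|\bar E|/(\gamma_iN)$ values on $\bar E$. By
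Lemma~\ref{lemma-mix}, $|E|\ge|\bar E|\ge\gamma_i^2N^2|Z_i|/2$. Since $\lambda$ takes at most $K_i^2N^2$ values
on $E$, one of them is shared by at least $\beta_i|Z_i|$ elements of $E$. As $\{y\}\times E\subseteq T$, the lemma
follows.
\end{proof}

We are now ready to prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $k=2(C+4r+2)$; note that $k=O(|V(F)|^3)$ and that $k$ does not depend on $d$. Let $G$ be the graph
constructed above. It is $C_4$-free by (F2) for the last stage. For a type $t$, consider any stage $i$ with
$t\in\tau_i$. Each $t$-flat of stage $i$ is an active flat of some level $j$ of this stage. It thus has at least
$|W_j^t|\ge P_j\ge dR_j$ points, and it consists of at most $R_j$ pieces. Hence, there are at most $|A|/d$ final
$t$-pieces, and $|B|\le|A|$. It follows that $G$ has average degree at least $d/2$.

Let $H$ be a subgraph of $G$ of average degree at least $k$, and let $S=V(H)\cap A'$. Call an edge of $H$ of type
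$t$ \emph{rich} if its end in $S$ is $t$-rich. By Lemma~\ref{lemma-light}, at most $|V(H)\cap B|+(C+1)|S|$ edges
of $H$ are not rich. Hence, there are at least $(4r+1)|S|$ rich edges, and at least $|S|/d$ points of $S$ are
incident with more than $4r$ rich edges.

Consider such a point $a$. Let $\tau$ be the set of the $r$ smallest types of its rich edges. For each of the at
least $3r+1$ remaining types $t$ of its rich edges, choose a stage $i$ such that $a$ is $(i,t)$-rich. Let
$(i_1,t_1)$ be one of these pairs with $i_1$ largest. Discard the types in $\tau_{i_1}$, and repeat this to select
$(i_2,t_2)$, $(i_3,t_3)$ and $(i_4,t_4)$. Then $i_1>i_2>i_3>i_4$ and $t_3,t_4\notin\tau_{i_2}$. There are at most
$M(Md)^4$ possible outcomes. So, we can fix $\tau$ and the four pairs so that they are the outcome for all points
of a set $T\subseteq S$ of size at least $4\eta|S|$.

Let $\tau=\tau_i$. We have $\max\tau_i<t_1\le\max\tau_{i_1}$, and thus $i>i_1$ and $\eps_i\le\beta_{i_1}$. By
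Lemma~\ref{lemma-main}, $T$ has density at least $\eps_i$ in some set $\{y\}\times Z_{i_1}$. This set is
partitioned into cells of stage $i$, and so $T$ has density at least $\eps_i$ in one of them; let $j=(i,c)$ be the
level of this cell. Some class of the cell contains at least $\eps_iR_j^{-r}|U_j|$ points of $T$. As these points
are not bad, there are points $a_1,\ldots,a_n\in T$ in this class whose $c$-th labels are
$u+he_1,\ldots,u+he_n$, where $h\ne0$.

Let $t\in\tau$. The labels of the points $a_l$ with $l\in F_i(t)$ differ by elements of $W_j^t$, and so these
points lie in one active $t$-flat of level $j$. They have the same tag, and thus they belong to the same final
$t$-piece $b_t$. Each point of $T$ is incident with an edge of $H$ of type $t$, and therefore $a_lb_t\in E(H)$
for all $l\in F_i(t)$. On the other hand, if $l\in F_i(t)$ and $l'\notin F_i(t)$, then
$h(e_l-e_{l'})\notin W_j^t$. By (F3), the projections of $a_l$ and $a_{l'}$ to $Y_i$ lie in different $t$-flats,
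and so $a_{l'}\notin b_t$. We conclude that $a_1,\ldots,a_n$ and the pieces $b_t$ for $t\in\tau$ form a copy of
$F$ in $H$ which is induced in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-char}]
If (a) holds, then all $C_4$-free bipartite graphs are $F$-free. Hence, Theorem~\ref{thm-ko} gives
$\text{(a)}\Rightarrow\text{(b)}$ and Theorem~\ref{thm-ind} gives $\text{(a)}\Rightarrow\text{(c)}$. An $F$-free
graph has no induced copy of $F$, and thus $\text{(c)}\Rightarrow\text{(d)}$.

If (a) fails, then $F$ is a $C_4$-free bipartite graph, and the graphs from Theorem~\ref{thm-main} show that (b)
fails. Let $\GG$ be the class of all their induced subgraphs. This class is hereditary, it contains neither $K_3$
nor $K_{3,3}$, and its average degree is unbounded. However, its members with no induced copy of $F$ have average
degree less than $k$. So, (d) fails as well.
\end{proof}

\end{document}
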